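\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title[Incidence estimates for separated point--line pairs]{Incidence estimates for separated point--line pairs and Heilbronn's triangle problem in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take $n$ points in $[0,1]^d$ and a line through each, with every line at distance at least $\delta$ from the other points. Maldague, Wang and Zakharov raised the problem of proving $n\le\delta^{-d+1/d-o(1)}$. We show that this bound is false for every $d\ge3$, by constructing $\delta^{-d+2^{1-d}+o(1)}$ such pairs. For $d=3$ we also prove $n\le\delta^{-3+1/110-o(1)}$, using the high-low method, induction on scales and decoupling. It follows that any $n$ points in the unit cube span a triangle of area $O(n^{-2/3-1/1000})$. The previous gain over the exponent $2/3$ was about $10^{-100}$.
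\end{abstract}

\maketitle

\section{Introduction}

Fix a dimension $d\ge2$ and a scale $\delta\in(0,1]$. A \emph{point--line pair} is a point of $[0,1]^d$ together with a line through it.

\begin{defn}
Let $N_d(\delta)$ be the largest number of point--line pairs $(p_i,\ell_i)$ such that $\dist(p_i,\ell_j)\ge\delta$ whenever $i\ne j$.
\end{defn}

The \emph{minimal distance problem} asks for the order of growth of $N_d(\delta)$. The points are $\delta$-separated, so $N_d(\delta)\lesssim\delta^{-d}$. Parallel lines give $N_d(\delta)\gtrsim\delta^{1-d}$.

In the plane the answer is $\delta^{-3/2+o(1)}$. The upper bound is due to Cohen, Pohoata and Zakharov \cite{CPZ}. The lower bound is due to Pohoata \cite{P}, following \cite{LZ,HPVZ}. Stacking copies of his example gives $N_d(\delta)\ge\delta^{-d+1/2+o(1)}$. Hunter, Pohoata, Verstra\"ete and Zhang \cite{HPVZ} showed that the best possible saving over the exponent $d$ tends to zero as $d\to\infty$.

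For $d\ge3$, the only nontrivial upper bound we know of is that of Maldague, Wang and Zakharov \cite{MWZ}, who proved $N_3(\delta)\lesssim\delta^{-3+\gamma}$ for a very small $\gamma>0$. They tentatively identified $N_d(\delta)\le\delta^{-d+1/d-o(1)}$, which they call $\mathrm{PL}_d(1/d)$, as the limit of analytic methods, and raised the problem of reaching it. Our first theorem settles this in the negative for all $d\ge3$.

\begin{theorem}\label{lower}
For every $d\ge2$ and $\eps>0$, we have $N_d(\delta)\gtrsim_{d,\eps}\delta^{-d+2^{1-d}+\eps}$.
\end{theorem}

Most of the paper is devoted to the following upper bound.

\begin{theorem}\label{upper}
For every $\eps>0$, we have $N_3(\delta)\lesssim_\eps\delta^{-3+1/110-\eps}$.
\end{theorem}

Thus the true saving in $\R^3$ lies between $1/110$ and $1/4$. We do not determine it, and we prove no upper bound for $d\ge4$.

Theorem \ref{upper} applies to Heilbronn's triangle problem. By pigeonholing, any $n$ points of $[0,1]^3$ span a triangle of area $O(n^{-2/3})$. This was improved to $O(n^{-2/3-c})$ in \cite{MWZ}, whose authors estimate that their proof gives $c\approx10^{-100}$.

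\begin{corollary}\label{heilbronn}
Among any $n\ge3$ points of $[0,1]^3$, some three span a triangle of area $\lesssim_\eps n^{-2/3-1/987+\eps}$.
\end{corollary}

Our starting point is the scheme of Fu and Ren \cite{FR}, which rests on the high-low method of Guth, Solomon and Wang \cite{GSW}. One imposes a spacing condition whose constant can be followed through changes of scale. One then compares the incidences of thin tubes with those of their thickenings, bounds the difference by Fourier analysis, and inducts on scales. Comparisons of this kind entered Heilbronn's problem with Roth \cite{R}. We use the rescalings of point--line pairs from \cite{CPZ,MWZ}.

As explained in \cite{MWZ}, the $L^2$ bound for the high frequencies just fails to give any gain in $\R^3$. We replace it by a weighted X-ray estimate, Proposition \ref{xray}, which comes from decoupling for the hyperbolic paraboloid. It shows that an extremal configuration has few incidences even at coarse scales. This contradicts a lower bound, Lemma \ref{positive}, that holds for every configuration.

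Section 2 proves Theorem \ref{lower}. Section 3 introduces the spacing condition and handles the nearly planar case. Section 4 contains the high-low argument. In Section 5 we close the induction and deduce Theorem \ref{upper} and Corollary \ref{heilbronn}. Lemma \ref{positive} is proved in the Appendix.

\medskip\noindent\textbf{Notation.} We write $U\lesssim V$ if $U\le CV$, and $U\sim V$ if also $V\lesssim U$. The constant $C$ may depend on fixed exponents, including $\eps$, but not on scales, configurations, or the constant $K$ of Section 3. We write $|\mu|$ for the total mass of a measure, $\|\cdot\|$ for the operator norm of a matrix, and $e(u)=e^{2\pi iu}$. A \emph{dyadic rectangle} is a product of two dyadic intervals.

\section{Constructions}

We prove Theorem \ref{lower}. Two ideas come from Pohoata \cite{P}: the trace form of a totally real field rules out exact incidences, and the norm turns this into separation. What is new is to iterate over the coordinates. We expand the first coordinate $t$ into $d-1$ digits, and use the $j$th digit as the $j$th slope. An incidence in the first $j$ of the remaining coordinates forces the first $j$ digits to agree. This shortens the range of $t$, which leaves room for a much larger slope in the next coordinate.

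\subsection{The configuration}
Let $\cO$ be the ring of integers of a totally real field of degree $k$. It is a lattice of rank $k$ under the inner product $\langle a,b\rangle=\Tr(ab)$. The associated length satisfies $|ab|\le|a||b|$, bounds every conjugate, and is at least $1$ on nonzero elements. In this section constants may depend on $d$ and the field.

Let $m=d-1$, let $Q$ be a large integer, and put
\[
Y=Q^{2^m},\qquad T_j=YQ^{-2^j}\quad(0\le j\le m),\qquad V_j=Q^{2^{j-1}}\quad(1\le j\le m).
\]
Then $V_jT_j=T_{j-1}$ and $V_jT_{j-1}=Y$. Consider all $(u,x)\in\cO^m\times\cO^m$ with $|u_j|\le V_j/10$ and $|x_j|\le Y$. There are $\gtrsim T_0^kY^{mk}$ of them. Set
\[
t_j=\sum_{i>j}T_iu_i,\qquad t=t_0,
\]
so that $|t_j|\le T_j/5$. The $m$ integers
\[
c_j=\Tr\big(2x_j-2u_jt_{j-1}+T_ju_j^2\big)
\]
are $O(Y)$. Hence they are all constant on a set $\mathcal A$ of our tuples with
\[
\#\mathcal A\gtrsim T_0^kY^{mk-m}=Y^{k(d-2^{1-d})-m}.
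\]

\subsection{Separation}
For $(u,x),(u',x')\in\mathcal A$, put $D_j=x_j'-x_j-u_j(t'-t)$.

\begin{lemma}\label{digits}
If $D_1=\dots=D_j=0$, then $u_i=u_i'$ for all $i\le j$.
\end{lemma}

\begin{proof}
By induction we may assume $u_i=u_i'$ for $i<j$. Then $t'-t=t'_{j-1}-t_{j-1}$, so $x_j'-x_j=u_j(t'_{j-1}-t_{j-1})$. Write $h=u_j-u_j'$. Since $t'_{j-1}=T_ju_j'+t_j'$,
\[
0=c_j'-c_j=\Tr\big(2ht'_{j-1}+T_j(u_j'^2-u_j^2)\big)=-T_j|h|^2+2\langle h,t_j'\rangle.
\]
Thus $|h|^2\le\frac25|h|$, which forces $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Take distinct elements of $\mathcal A$. If every $D_j$ vanished, Lemma \ref{digits} would give $u=u'$, and hence $t=t'$ and $x=x'$. So there is a first $j$ with $D_j\ne0$. The digits before the $j$th agree, so $|t'-t|\le T_{j-1}$ and $|D_j|\le3Y$. Fix a real embedding $\iota$. The field norm of $D_j$ is a nonzero integer, so $|\iota(D_j)|\ge(3Y)^{1-k}$.

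Assign to $(u,x)$ the point $(\iota(t)/Y,\iota(x)/Y^2)\in[-1,1]^d$ and the line through it in direction $(1,\iota(u)/Y)$. The slopes are bounded, so each line has distance $\gtrsim Y^{-k-1}$ from the other points. Rescale to $[0,1]^d$, and choose $Q$ so that this separation is at least $\delta$ and $Y^{-k-1}\sim\delta$. We obtain
\[
N_d(\delta)\gtrsim\delta^{-(k(d-2^{1-d})-m)/(k+1)}.
\]
The real subfields of cyclotomic fields provide arbitrarily large $k$.
\end{proof}

\section{Combinatorial upper bound}

From now on $d=3$. Fix $0<\gamma<1/110$ and choose exponents
\begin{equation}\label{exponents}
s=3-\gamma,\qquad\beta=\tfrac{14}9,\qquad\alpha=s-\beta,\qquad4\gamma<c<\tfrac1{22}-\gamma.
\end{equation}

\subsection{The spacing condition}
A triple $\omega=(t,x,v)\in\R\times\R^2\times\R^2$ represents the point $(t,x)$ and the line through it in direction $(1,v)$. Let
\[
\Omega=\{|t|\le1,\ |x|\le1,\ |v|\le1\},\qquad D(\omega,\omega')=x'-x-(t'-t)v.
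\]
For $M\in GL_2(\R)$, a finite set $X\subset\Omega$ is \emph{$M$-separated} if $|MD(\omega,\omega')|\ge1$ for all distinct $\omega,\omega'\in X$. We always denote the singular values of $M$ by $A\le B$, and put
\[
\varphi(M)=\max(1,A)^\alpha\max(1,B)^\beta=\max\big(1,\ \|M\|^\beta,\ \|M\|^{\beta-\alpha}|\det M|^\alpha\big).
\]
As $\beta\ge\alpha$, the second expression shows that $\varphi(MS)\le\varphi(M)\varphi(S)$. The statement we will prove by induction is the following.

\begin{theorem}\label{aniso}
Every $M$-separated set $X\subset\Omega$ satisfies $\#X\lesssim\varphi(M)$.
\end{theorem}

For $r>0$ and $S\in GL_2(\R)$, a \emph{box of type $(r,S)$} is a set $g(\Omega)$, where
\[
g(t,x,v)=(t_0+rt,\ x_0+rtv_0+Sx,\ v_0+r^{-1}Sv).
\]
Composing such maps multiplies their types, and $D(g\omega,g\omega')=SD(\omega,\omega')$.

\begin{defn}
For $K\ge1$, an $(M,K)$-set is an $M$-separated set $X\subset\Omega$ that has at most $K\varphi(MS)$ elements in every box of type $(r,S)$ with $\|S\|\le1$.
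\end{defn}

If $X$ is $M$-separated, then $g^{-1}(X)\cap\Omega$ is $MS$-separated. If $X$ is an $(M,K)$-set and $\|S\|\le1$, then $g^{-1}(X)\cap\Omega$ is an $(MS,K)$-set. Taking $r=1$ and $S$ orthogonal, we may always assume $M=\diag(B,A)$.

\subsection{The nearly planar case}
We use the bound $N_2(\delta)\lesssim_\eps\delta^{-3/2-\eps}$ of \cite[Theorem 1.1]{CPZ}. A similar reduction to the plane appears in \cite{MWZ}.

\begin{lemma}\label{planar}
An $M$-separated set has $\lesssim\max(1,A)^2\max(1,B)^{\beta-1/36}$ elements.
\end{lemma}

\begin{proof}
Divide the set into $O(\max(1,A)^2)$ classes, in each of which $x_2-tv_2$ and $v_2$ vary by at most $1/(4A)$. The second coordinate of $D$ is
\[
D_2=(x_2'-t'v_2')-(x_2-tv_2)+t'(v_2'-v_2).
\]
Distinct elements of one class therefore have $A|D_2|\le1/2$, and hence $B|D_1|\ge1/2$. So the planar points $(t,x_1)$, with lines of slope $v_1$, are separated at scale $1/(3B)$. Apply the planar bound, noting that $\beta-1/36=3/2+1/36$.
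\end{proof}

\section{Fourier analytic upper bound}

\subsection{A weighted X-ray estimate}
We need the $\ell^2$ decoupling theorem for the hyperbolic paraboloid, due to Guth, Maldague and Oh \cite{GMO}; see also \cite{DW}.

\begin{theorem}[\cite{GMO}]\label{gmo}
Let $H\ge1$ be a power of $2$. Suppose $F\in L^4(\R^3)$ has Fourier support within $O(1/H)$ of $\{(\phi,t,t\phi):0\le\phi,t\le1\}$. Let $F_\tau$ be its Fourier restriction to $\tau\times\R$. Then
\[
\|F\|_4^2\lesssim_\eps H^\eps\sum_\tau\|F_\tau\|_4^2,
\]
where $\tau$ runs over all dyadic rectangles with area $1/H$ and sides at most $1$.
\end{theorem}

For $f$ on $\R\times\R^2$ and $(y,v)\in\R^2\times\R^2$, let $\cX f(y,v)=\int f(t,y+tv)\,dt$. Put $\Sigma=\{\xi\in\R^2:\frac14\le|\xi_1|\le2,\ |\xi_2|\le2\}$.

\begin{prop}\label{xray}
Let $R\ge1$. Let $f\in L^2\cap L^\infty$ vanish for $|t|>2$, and suppose each $f(t,\cdot)$ has Fourier support in $\Sigma$. Let $\nu$ be a finite measure on $\{(y,v):|v_2|\le R\}$ such that
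\begin{equation}\label{planks}
\nu(z+W\times W)\le Pb^\beta
\end{equation}
for all $z\in\R^4$ and all $1\times b$ rectangles $W\subset\R^2$, of any orientation, with $1\le b\le R$. Then
\[
\int|\cX f|^2\,d\nu\lesssim_\eps R^{9/11+\eps}P^{10/11}|\nu|^{1/11}\|f\|_2^{20/11}\|f\|_\infty^{2/11}.
\]
\end{prop}

The iteration below is a weighted form of refined decoupling \cite{GIOW}; compare \cite{CIW}. The approximation of a cone by a cylinder comes from \cite{PS}.

\begin{proof}
\textbf{Step 1: Fourier support.} Choose a Schwartz function $\eta$ with $|\eta|\ge1$ on $[-1,1]$ and $\hat\eta$ supported in $[-\frac14,\frac14]$. Put $G(y,v)=\eta(v_2/R)\cX f(y,v)$. If $\hat f(t,\xi)$ denotes the partial Fourier transform, then
\[
\hat G(\xi,\zeta)=|\xi_1|^{-1}\hat f(\zeta_1/\xi_1,\xi)\,R\,\hat\eta\big(R(\zeta_2-\zeta_1\xi_2/\xi_1)\big).
\]
Thus $\|G\|_2^2\sim R\|f\|_2^2$, and $\hat G$ is supported on points
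\[
\xi_1(1,\phi,t,t\phi+u),\qquad\tfrac14\le|\xi_1|\le2,\quad|\phi|\le8,\quad|t|\le2,\quad|u|\le1/R.
\]
In particular $|G|^2\lesssim|G|^2*|k|$ for a fixed even Schwartz function $k$. Replacing $\nu$ by $\nu*|k|$, it suffices to bound $\int|G|^2\nu$ when $\nu$ is a function on $\R^4$ that satisfies $\nu\lesssim P$, and \eqref{planks} up to a constant.

Let $n=\lceil1/\eps\rceil$, and let $H$ be the power of $2$ with $H^n\le R<(2H)^n$. Divide the range of $\xi_1$ into $O(H)$ intervals of length at most $1/H$, and fix one. For a dyadic rectangle $\theta$, let $G_\theta$ be the Fourier restriction of $G$ to the region where $\xi_1$ lies in this interval and $(t,\phi)\in\theta$. The region is an intersection of six half-spaces, so this restriction is uniformly bounded on $L^4$. At the cost of a factor $H^2\le R^{2\eps}$, it suffices to bound $\int|G_{\theta_0}|^2\nu$ for one unit square $\theta_0$.

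\smallskip
\textbf{Step 2: one decoupling step.} For $\theta=[t_0,t_0+r)\times[\phi_0,\phi_0+a)$, let $L_\theta$ be the linear map with
\[
L_\theta(1,\phi,t,t\phi+u)=\big(1,\ \phi_0+a\phi,\ t_0+rt,\ (t_0+rt)(\phi_0+a\phi)+rau\big).
\]
Its determinant is $r^2a^2$. With $\mathbf n=(1,\phi_0)$, its transpose is
\begin{equation}\label{transpose}
L_\theta^*(y,v)=\big(\mathbf n\cdot(y+t_0v),\ a(y_2+t_0v_2),\ r\,\mathbf n\cdot v,\ rav_2\big).
\end{equation}
Fix a Schwartz function $\eta_0$ on $\R^4$ with $\|\eta_0\|_4=1$ and Fourier support in the unit ball. Define the probability density $h_\theta(z)=H^{-4}r^2a^2|\eta_0(L_\theta^*z/H)|^4$. We claim that if $\theta\subset\theta_0$ has area at least $H/R$, then pointwise
\begin{equation}\label{step}
(|G_\theta|^4*h_\theta)^{1/2}\lesssim H^\eps\sum_{\theta'}(|G_{\theta'}|^4*h_\theta)^{1/2}.
\end{equation}
Here $\theta'$ runs over the dyadic rectangles in $\theta$ of area $|\theta|/H$.

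To see this, use $L_\theta^*z$ as the variable. Then $\theta$ becomes $[0,1)^2$ and $|u|\le1/H$. Multiply $G_\theta$ by $\eta_0((z_0-\cdot)/H)$. The product has Fourier support within $O(1/H)$ of $\{\lambda_0(1,\phi,t,t\phi):0\le\phi,t\le1\}$, for a fixed $\lambda_0$ with $|\lambda_0|\sim1$. Freeze the first variable and apply Theorem \ref{gmo}, dilated by $\lambda_0$, in the other three. Then integrate in the first variable using Minkowski's inequality. Each resulting rectangle $\tau$ has both sides at least $1/H$. Its piece is therefore a Fourier restriction of a sum of $O(1)$ functions $\eta_0((z_0-\cdot)/H)G_{\theta'}$, where the $\theta'$ are neighbors of $\tau$ of the same shape. These restrictions are bounded on $L^4$, and \eqref{step} follows.

\smallskip
\textbf{Step 3: iteration.} For a probability measure $\sigma$ on $\R^4$, put
\[
\Phi(\theta,\sigma)=\int(|G_\theta|^4*\sigma)^{1/2}(\nu*\sigma)^{1/2}.
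\]
Cauchy--Schwarz gives $(UV)^{1/2}*\sigma'\le(U*\sigma')^{1/2}(V*\sigma')^{1/2}$, so $\Phi(\theta,\sigma)\le\Phi(\theta,\sigma*\sigma')$. By Minkowski's inequality, \eqref{step} also holds with $\sigma*h_\theta$ in place of $h_\theta$. Therefore
\[
\Phi(\theta,\sigma)\lesssim H^\eps\sum_{\theta'}\Phi(\theta',\sigma*h_\theta).
\]
Start with $\sigma$ the point mass at $0$ and apply this $n$ times. Since $\nu\lesssim P^{1/2}\nu^{1/2}$,
\begin{equation}\label{chains}
\int|G_{\theta_0}|^2\nu\lesssim R^\eps P^{1/2}\sum_{\theta_0\supset\dots\supset\theta_n}\Phi(\theta_n,h_{\theta_0}*\dots*h_{\theta_n}),
\end{equation}
where $|\theta_j|=H^{-j}$. Each $\theta_n$ ends at most $(1+\log_2H)^n\lesssim R^\eps$ chains, and it has $\lesssim R^\eps$ possible shapes. Losing $R^{2\eps}$, we fix one shape $r\times a$, with $ra\sim1/R$, and one chain for each $\theta$ of that shape. Write $\sigma_\theta$ for the corresponding convolution. We bound $\sum_\theta\Phi(\theta,\sigma_\theta)$ in two ways.

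\smallskip
\textbf{Step 4: a bound for small $a$.} Let $W=\{x\in\R^2:|\mathbf n\cdot x|\le1,\ |x_2|\le1/a\}$. By \eqref{transpose}, $|L_\theta^*(y,v)|\le1$ implies $y+t_0v\in W$ and $v\in r^{-1}W$. This set is covered by $O(r^{-2})$ translates of $W\times W$. Hence \eqref{planks} gives
\[
\|\nu*\sigma_\theta\|_\infty\le\|\nu*h_\theta\|_\infty\lesssim r^2a^2\cdot r^{-2}Pa^{-\beta}=Pa^{4/9}.
\]
In the variable $L_\theta^*z$, the function $G_\theta$ has Fourier support in a ball of radius $O(1)$. The maps $L_{\theta_j}^{-1}L_\theta$ have norm $O(1)$, so in this variable $\int(1+|z|/H)^5d\sigma_\theta\lesssim1$. By Cauchy--Schwarz, $\sum_q\sigma_\theta(q)^{1/2}\lesssim H^2$, where $q$ runs over the unit lattice cubes. It follows that
\[
\int(|G_\theta|^4*\sigma_\theta)^{1/2}\le\sum_q\sigma_\theta(q)^{1/2}\int\sup_{z-q}|G_\theta|^2\,dz\lesssim H^2\|G_\theta\|_2^2.
\]
The outer terms scale in the same way when we return to the original variable. The $G_\theta$ are orthogonal, so
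\begin{equation}\label{first}
\sum_\theta\Phi(\theta,\sigma_\theta)\lesssim H^2P^{1/2}a^{2/9}R\|f\|_2^2.
\end{equation}

\smallskip
\textbf{Step 5: a bound for large $a$.} By Cauchy--Schwarz, $\Phi(\theta,\sigma_\theta)\le|\nu|^{1/2}\|G_\theta\|_4^2$. Define $f_\theta$ by restricting $f$ to $t_0\le t<t_0+r$ and applying the Fourier multiplier $\chi_0(\xi_1)\chi_0((\xi_2-\phi_0\xi_1)/a)$. Here $\chi_0$ is a fixed smooth bump equal to $1$ on $[-2,2]$. These multipliers have bounded overlap on $\Sigma$, and their kernels have bounded $L^1$ norm. So $\tilde G_\theta=\eta(v_2/R)\cX f_\theta$ satisfies
\[
\|\tilde G_\theta\|_\infty\lesssim r\|f\|_\infty,\qquad\sum_\theta\|\tilde G_\theta\|_2^2\lesssim R\|f\|_2^2.
\]
The Fourier restriction from Step 1 maps $\tilde G_\theta$ to $G_\theta$, so $\|G_\theta\|_4^2\lesssim\|\tilde G_\theta\|_\infty\|\tilde G_\theta\|_2$. There are $O(R)$ rectangles $\theta$, and $rR\sim1/a$. Thus
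\begin{equation}\label{second}
\sum_\theta\Phi(\theta,\sigma_\theta)\lesssim a^{-1}|\nu|^{1/2}\|f\|_\infty\|f\|_2.
\end{equation}
Take the geometric mean of \eqref{first} and \eqref{second} with weights $9/11$ and $2/11$. The powers of $a$ cancel. Inserting the result in \eqref{chains} proves the proposition with $O(\eps)$ in place of $\eps$.
\end{proof}

\subsection{The upper bound for incidences}
At its own scale, a separated set has only the trivial incidences. We now transfer this information to thickened lines.

\begin{prop}\label{highlow}
Let $X$ be an $(M,K)$-set with $1\le A\le B\le A^{200}$. For $1/A\le w\le1$,
\[
\#\{(\omega,\omega')\in X^2:|D(\omega,\omega')|\le w\}\lesssim w^{2+c}K\varphi(M)\,\#X.
\]
\end{prop}

\begin{proof}
Assume $M=\diag(B,A)$. Let $\mu$ be counting measure on $X$ divided by $K\varphi(M)$, so $|\mu|\le1$. For a function $k$ on $\R^2$, put $\cI(k)=\iint k(D(\omega,\omega'))\,d\mu(\omega)\,d\mu(\omega')$. Fix a Schwartz function $\psi\ge0$ that is positive on the closed unit disc, with $\hat\psi(0)=1$ and $\hat\psi$ supported in the unit disc. It suffices to prove
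\begin{equation}\label{goal}
\cI\big(w^{-2}\psi(\cdot/w)\big)\lesssim w^c|\mu|.
\end{equation}
By \eqref{exponents} we can fix $\eps>0$ with $c+5\eps\le\frac1{22}-\gamma$. Let $\lambda=A^\eps$.

\smallskip
\textbf{The finest scale.} Let $k_*(y)=\lambda^2AB\,\psi(\lambda My)$. The diagonal contributes $\lesssim\lambda^2AB|\mu|/\varphi(M)\le A^{-1/2}|\mu|$ to $\cI(k_*)$. Off the diagonal $|\lambda MD|\ge A^\eps$, so $k_*(D)\lesssim A^{-1}$ by rapid decay and $B\le A^{200}$. Thus $\cI(k_*)\lesssim w^c|\mu|$.

\smallskip
\textbf{Frequency decomposition.} The difference between the kernel in \eqref{goal} and $k_*$ has Fourier transform
\[
\hat\psi(w\xi)-\hat\psi\Big(\frac{\xi_1}{\lambda B},\frac{\xi_2}{\lambda A}\Big).
\]
This is $O(w|\xi|)$, and it is supported where $|\xi_1|\le\lambda B$ and $|\xi_2|\le\lambda A$. Split it smoothly into a piece on $|\xi|\le2$ and pieces on $R/2\le|\xi|\le2R$, for dyadic $2\le R\lesssim\lambda B$. The first piece contributes $O(w|\mu|)$. For the others, set
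\[
R_1=R,\qquad R_2=\begin{cases}R,&R\le4\lambda A,\\ \lambda A,&R>4\lambda A,\end{cases}\qquad N=\diag(R_1,R_2).
\]
If $R>4\lambda A$, then $|\xi_1|\ge R/4$ on the support. If $R\le4\lambda A$, split once more so that $|\xi_1|\ge R/4$ or $|\xi_2|\ge R/4$. In this case $R_1=R_2$, and the second alternative is treated by applying Proposition \ref{xray} with the coordinates exchanged. So each piece has kernel
\[
\min(1,Rw)\,k_R(y),\qquad k_R(y)=R_1R_2\,\kappa(Ny),
\]
where $\kappa$ has uniformly bounded Schwartz seminorms and $\hat\kappa$ is supported in $\Sigma$. We will show that
\begin{equation}\label{piece}
|\cI(k_R)|\lesssim R_2^{-c-\eps}|\mu|.
\end{equation}
This implies \eqref{goal}, because $\sum_R\min(1,Rw)R_2^{-c-\eps}\lesssim w^c+A^{-c-\eps}\log(2A)\lesssim w^c$.

\smallskip
\textbf{One piece.} Let $P=\varphi(MN^{-1})/\varphi(M)$. If $R\le A$, then $P=R^{-s}$. If $R>A$, then $A\le R_2\le4\lambda A$ and $\varphi(MN^{-1})\lesssim(\lambda B/R_1)^\beta$. In both cases
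\begin{equation}\label{P}
P\lesssim R_1^{-\beta}R_2^{-\alpha+3\eps}.
\end{equation}

Let $\nu$ be the image of $\mu$ under $(t,x,v)\mapsto(N(x-tv),Nv)$. Its last coordinate is bounded by $R_2$. Let $W$ be a $1\times b$ rectangle centered at $0$, with $1\le b\le R_2$. It lies in the image of the unit disc under a matrix $U$ with singular values $1$ and $b$. The part of $\Omega$ that maps into $z+W\times W$ is covered by $O(1)$ boxes of type $(1,N^{-1}U)$, and $\|N^{-1}U\|\le1$. Hence
\[
\nu(z+W\times W)\lesssim\varphi(MN^{-1}U)/\varphi(M)\le Pb^\beta.
\]

Choose an even Schwartz function $\chi$ with $\hat\chi=1$ on $[-3,3]$, and define
\[
f(\tau,y)=\int R_1\chi(R_1(\tau-t'))\,\kappa(Nx'-y)\,d\mu(\omega').
\]
For $|v|\le1$, the function $\tau\mapsto\kappa(Nx'-N(x-tv)-\tau Nv)$ has frequencies in $[-3R_1,3R_1]$. Convolution with $R_1\chi(R_1\cdot)$ therefore leaves it unchanged, and
\[
\cI(k_R)=R_1R_2\int\cX f\,d\nu.
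\]
We may discard the part of $f$ with $|\tau|>2$, which contributes $O(R_1^{-1}|\mu|)$. Each set $\{\omega'\in\Omega:|t'-t_0|\le1/R_1,\ |N(x'-x_0)|\le1\}$ lies in a box of type $(1/R_1,N^{-1})$, so it has measure at most $P$. Thus $\|f\|_\infty\lesssim R_1P$. Also $\|f\|_1\lesssim|\mu|$, so $\|f\|_2^2\lesssim R_1P|\mu|$.

By Cauchy--Schwarz and Proposition \ref{xray} at scale $R_2$,
\begin{align*}
|\cI(k_R)|^2&\lesssim(R_1R_2)^2|\mu|\cdot R_2^{9/11+\eps}P^{10/11}|\mu|^{1/11}(R_1P|\mu|)^{10/11}(R_1P)^{2/11}\\
&=|\mu|^2R_1^{34/11}R_2^{31/11+\eps}P^2.
\end{align*}
Insert \eqref{P}. The exponent of $R_1$ becomes $\frac{34}{11}-\frac{28}9<0$, and $R_1\ge R_2$. Therefore
\[
|\cI(k_R)|^2\lesssim|\mu|^2R_2^{65/11-2s+7\eps}=|\mu|^2R_2^{-1/11+2\gamma+7\eps}.
\]
By the choice of $\eps$, this gives \eqref{piece}.
\end{proof}

\section{Proof of Theorems \ref{aniso} and \ref{upper}, and Corollary \ref{heilbronn}}

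We will play Proposition \ref{highlow} against the following lower bound. It takes the place of the initial estimates in \cite{CPZ,MWZ}, and it needs no spacing hypothesis.

\begin{lemma}\label{positive}
Let $0<p<1/2$ and $0<w\le1$. Every finite measure $\mu$ on $\Omega$ satisfies
\[
\iint_{|D(\omega,\omega')|\le w}\frac{d\mu(\omega)\,d\mu(\omega')}{(|t-t'|+w)^{1-p}(|v-v'|+w)^{1+p}}\gtrsim_pw^2|\mu|^2.
\]
\end{lemma}

\subsection{Extremal sets are nearly planar}

\begin{prop}\label{extremal}
Let $X$ be an $(M,K)$-set with $\#X\ge\frac12K\varphi(M)$ and $B\le A^{72}$. Then $A\lesssim1$.
\end{prop}

\begin{proof}
We may assume $A$ is large. Let $\mu$ be counting measure on $X$ divided by $K\varphi(M)$, so that $\frac12\le|\mu|\le1$. Write
\[
I_\mu(r,\rho,w)=(\mu\times\mu)\{|t-t'|\le r,\ |v-v'|\le\rho,\ |D|\le w\}.
\]
The condition on directions is vacuous when $\rho\ge2$.

\smallskip
\textbf{Step 1: nearby points.} We claim that
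\begin{equation}\label{local}
I_\mu(r,2,w)\lesssim(w/r)^{2+c}r^s\qquad(A^{-1/2}\le w\le r).
\end{equation}
For $r\ge1/10$ this follows directly from Proposition \ref{highlow}, or is trivial if $w>1$. For $r<1/10$, consider the boxes of type $(10r,10r\,\mathrm{Id})$ with $v_0=0$ and $(t_0,x_0)\in r\Z^3$. They have bounded overlap, and any $\omega,\omega'$ counted in \eqref{local} lie in a common box. The part of $X$ in each box rescales to a $(10rM,K)$-set. We have $10rA\ge A^{1/2}$ and $\varphi(10rM)=(10r)^s\varphi(M)$. Apply Proposition \ref{highlow} at width $w/(10r)$ and sum over the boxes.

\smallskip
\textbf{Step 2: nearby directions.} For a cube $Q\subset\R^3$, let $\mu(Q)$ be the measure of $\{(t,x)\in Q\}$. Call a dyadic cube of side $\ell\le1$ \emph{light} if $\mu(Q)<\ell^3/200$. Let $\mu'$ be the restriction of $\mu$ to the elements whose points lie in no light cube. The maximal light cubes in $[-1,2)^3$ are disjoint, so $|\mu'|\ge\frac12-\frac{27}{200}>\frac14$. We claim that
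\begin{equation}\label{caps}
I_{\mu'}(r,\rho,w)\lesssim w^{2+c-\gamma}r^{1-c-\gamma}\rho^{1-\gamma}
\end{equation}
whenever $A^{-1/2}\le w\le\min(r,1)$ and $\rho\ge A^{-1/2}$.

For $\rho\ge1$ this follows from \eqref{local}. For $\rho<1$, fix $\omega$ and let $Q$ be a dyadic cube with side in $(w/2,w]$. The set $\{\omega':(t',x')\in Q,\ |v'-v|\le\rho\}$ is covered by $O(\rho^{-2})$ boxes of type $(w,w\rho\,\mathrm{Id})$. Since $w\rho\ge1/A$, its measure is $\lesssim\rho^{-2}(w\rho)^s$. Unless $Q$ is light, this is $\lesssim w^{-\gamma}\rho^{1-\gamma}\mu(Q)$. Sum over the cubes that contain a point with $|t'-t|\le r$ and $|D|\le w$, and integrate in $\omega$. This gives
\[
I_{\mu'}(r,\rho,w)\lesssim w^{-\gamma}\rho^{1-\gamma}I_\mu(4r,2,4w),
\]
and \eqref{caps} follows from \eqref{local}.

\smallskip
\textbf{Step 3: the range $r\rho<w$.} In this range we claim that
\begin{equation}\label{doubling}
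I_{\mu'}(r,\rho,w)\lesssim\Big(\frac w{r\rho}\Big)^2I_{\mu'}(40r,4\rho,9r\rho).
\end{equation}
Take boundedly overlapping cells $\{|t-t_0|\le2r,\ |v-v_0|\le2\rho\}$ such that any $\omega,\omega'$ counted on the left lie in a common cell. In a cell, put $y=x-tv_0$. Then $|D-(y'-y)|\le8r\rho$. For any finite measure $\sigma$ on $\R^2$ and $u\le U$,
\[
(\sigma\times\sigma)\{|y-y'|\le U\}\lesssim(U/u)^2(\sigma\times\sigma)\{|y-y'|\le u\}.
\]
To check this, use a grid of squares $q$ of diameter $u$ and the inequality $2\sigma(q)\sigma(q')\le\sigma(q)^2+\sigma(q')^2$. Applying it in each cell with $U=9w$ and $u=r\rho$ proves \eqref{doubling}.

\smallskip
\textbf{Step 4: conclusion.} Take $w=A^{-1/4}$ and $p=c/2$. Lemma \ref{positive}, applied to $\mu'$, gives
\begin{equation}\label{sum}
1\lesssim\sum_{r,\rho}r^{c/2-1}\rho^{-1-c/2}w^{-2}I_{\mu'}(r,\rho,w),
\end{equation}
where $r$ and $\rho$ run over the dyadic numbers in $[w,2]$. Put $w_*=\min(w,r\rho)\ge A^{-1/2}$. By \eqref{caps} and \eqref{doubling},
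\[
w^{-2}I_{\mu'}(r,\rho,w)\lesssim w_*^{c-\gamma}r^{1-c-\gamma}\rho^{1-\gamma}.
\]
Since $c>4\gamma$, each term of \eqref{sum} is
\[
\lesssim w_*^{c-\gamma}(r\rho)^{-c/2-\gamma}\le w_*^{c/2-2\gamma}\le w^{c/2-2\gamma}.
\]
Thus $1\lesssim(\log A)^2A^{-(c-4\gamma)/8}$, which bounds $A$.
\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Theorem \ref{aniso}]
Fix $T\ge1$. Let $K$ be the supremum of $\#X/\varphi(M)$ over all $M$ with $\|M\|\le T$ and all $M$-separated $X\subset\Omega$. The points of such a set are $1/(2T)$-separated, so $1\le K<\infty$. By rescaling, every such $X$ is an $(M,K)$-set. Choose one with $\#X\ge\frac12K\varphi(M)$.

By Proposition \ref{extremal}, either $A\lesssim1$ or $A^2\le B^{1/36}$. In both cases Lemma \ref{planar} gives $\#X\lesssim\max(1,B)^\beta\le\varphi(M)$. Hence $K\lesssim1$, uniformly in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
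Take $N_3(\delta)$ pairs as in the definition. After permuting coordinates, at least a third of the lines have direction $(1,v)$ with $v\in[-1,1]^2$. Halve the last two coordinates. These pairs then form a subset of $\Omega$ that is $M$-separated for $M=2\delta^{-1}\mathrm{Id}$. Theorem \ref{aniso} gives $N_3(\delta)\lesssim\delta^{-3+\gamma}$, and $\gamma<1/110$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heilbronn}]
We use the reduction from \cite{CPZ,MWZ}, and may assume $n$ is large. Repeated pigeonholing gives $\lfloor n/4\rfloor$ disjoint pairs $\{p_i,q_i\}$ with $|p_i-q_i|\lesssim n^{-1/3}$. Let $\ell_i$ be the line through $p_i$ and $q_i$. By Theorem \ref{upper}, some $i\ne j$ satisfy $\dist(p_i,\ell_j)\lesssim n^{-110/329+\eps}$. The triangle $p_ip_jq_j$ has area $\lesssim n^{-1/3-110/329+\eps}$, and $\frac13+\frac{110}{329}=\frac23+\frac1{987}$.
\end{proof}

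\section{Appendix}

Here we prove Lemma \ref{positive}. The positivity behind it is a relative of Lieb's inequality $|x|(-\Delta)+(-\Delta)|x|\ge0$ in $\R^3$ \cite{L} and of its fractional versions \cite{CS}.

\begin{lemma}\label{psd}
Let $\tilde\mu$ be a smooth, compactly supported, real function on $\R^5$, and let $0<p<1/2$. Put
\[
E(k)=\iint k(D(\omega,\omega'))\,|t-t'|^{p-1}|v-v'|^{-1-p}\,\tilde\mu(\omega)\tilde\mu(\omega')\,d\omega\,d\omega'.
\]
Then $E(k)\ge0$ for every real even Schwartz function $k$ with $\hat k\ge0$.
\end{lemma}

\begin{proof}
Use Fourier inversion for $k$, together with the distributional identity
\[
|u|^{p-1}e(-u\,\xi\cdot v)=c_p\int|\tau+\xi\cdot v|^{-p}e(u\tau)\,d\tau,\qquad c_p>0.
\]
For fixed $\tau$ and $\xi\ne0$, let
\[
\ell(v)=\tau+\xi\cdot v,\qquad g(v)=|\ell(v)|^{-p}\iint e(\tau t+\xi\cdot x)\,\tilde\mu(t,x,v)\,dt\,dx.
\]
The function $g$ has compact support, and it is in $L^2$ because $p<1/2$. Taking real parts, we find $E(k)=\frac{c_p}2\iint\hat k(\xi)J(\tau,\xi)\,d\tau\,d\xi$, where
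\[
J=\iint g(v')\overline{g(v)}\,\frac{|\ell(v)|^p+|\ell(v')|^p}{|v-v'|^{1+p}}\,dv\,dv'.
\]
It remains to show $J\ge0$. For real $a,b$ and a constant $c_p'>0$,
\[
|a|^p+|b|^p=|a-b|^p+c_p'\int(e(au)-1)\overline{(e(bu)-1)}\,|u|^{-1-p}\,du.
\]
Insert this with $a=\ell(v')$ and $b=\ell(v)$. The integral term contributes a nonnegative amount, because the Riesz kernel $|v|^{-1-p}$ is positive definite on $\R^2$. The other term has kernel $|\xi\cdot(v'-v)|^p|v'-v|^{-1-p}$, which is homogeneous of degree $-1$. In polar coordinates, its contribution equals
\[
\frac12\int_{S^1}|\xi\cdot\vartheta|^p\int_{\vartheta^\perp}\Big|\int_\R g(y+u\vartheta)\,du\Big|^2dy\,d\vartheta\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{positive}]
Let $\tilde\mu$ be the convolution of $\mu$ with a standard mollifier of radius $w/100$, and define $E$ as in Lemma \ref{psd}. Fix a smooth even $\psi\ge0$, supported in the disc of radius $1/2$, with $\hat\psi\ge0$ and $\hat\psi(0)=2$. Put $\psi_w=w^{-2}\psi(\cdot/w)$.

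Moving $\omega,\omega'\in\Omega$ by at most $w/100$ changes $D$ by at most $w/2$. Averaging $|t-t'|^{p-1}|v-v'|^{-1-p}$ over these moves gives
\[
\lesssim(|t-t'|+w)^{p-1}(|v-v'|+w)^{-1-p}.
\]
Hence the integral in Lemma \ref{positive} is $\gtrsim w^2E(\psi_w)$.

There is a small disc about the origin on which $\hat\psi\ge1$. Fix an even Schwartz function $\chi\ge0$, positive on $\{|y|\le5\}$, such that $\hat\chi$ is supported in this disc and $\hat\chi\le1$. Then $\psi_w-\chi$ has nonnegative Fourier transform for all $w\le1$. By Lemma \ref{psd}, $E(\psi_w)\ge E(\chi)$. The kernel defining $E(\chi)$ is $\gtrsim1$ on the support of $\tilde\mu\times\tilde\mu$, so $E(\chi)\gtrsim|\mu|^2$.
\end{proof}

\begin{thebibliography}{HPVZ26}

\bibitem[CIW24]{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. 40 (2024).

\bibitem[CS13]{CS} L. Chen and H. Siedentop, \emph{Positivity of $|p|^a|q|^b+|q|^b|p|^a$}, J. Funct. Anal. 264 (2013).

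\bibitem[CPZ25]{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for incidences}, Invent. Math. 240 (2025), 1045--1118.

\bibitem[DW25]{DW} C. Demeter and S. Wu, \emph{Restriction and decoupling estimates for the hyperbolic paraboloid in $\R^3$}, arXiv:2505.09037.

\bibitem[FR24]{FR} Y. Fu and K. Ren, \emph{Incidence estimates for $\alpha$-dimensional tubes and $\beta$-dimensional balls in $\R^2$}, J. Fractal Geom. 11 (2024), 1--30.

\bibitem[GIOW20]{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).

\bibitem[GMO24]{GMO} L. Guth, D. Maldague and C. Oh, \emph{$l^2$ decoupling theorem for surfaces in $\R^3$}, arXiv:2403.18431.

\bibitem[GSW19]{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. 29 (2019).

\bibitem[HPVZ26]{HPVZ} Z. Hunter, C. Pohoata, J. Verstra\"ete and S. Zhang, \emph{Large point-line matchings and small Nikodym sets}, arXiv:2601.19879.

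\bibitem[Lie84]{L} E. H. Lieb, \emph{Bound on the maximum negative ionization of atoms and molecules}, Phys. Rev. A 29 (1984).

\bibitem[LZ25]{LZ} A. Logunov and D. Zakharov, \emph{A fractal-like configuration of point-line pairs for the minimal distance problem}, preprint (2025).

\bibitem[MWZ25]{MWZ} D. Maldague, H. Wang and D. Zakharov, \emph{Heilbronn's triangle problem in three dimensions}, arXiv:2510.26644.

\bibitem[Poh26]{P} C. Pohoata, \emph{The sharp exponent for the minimal distance problem}, arXiv:2607.20422.

\bibitem[PS07]{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

\bibitem[Rot72]{R} K. F. Roth, \emph{On a problem of Heilbronn, II}, Proc. London Math. Soc. (3) 25 (1972).

\end{thebibliography}

\end{document}
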